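# The Cohen–Jones–Segal conjecture for smooth hypersurfaces of degree $d$ in more than $2d$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n-1}_{\mathbb C}$ be any smooth hypersurface of degree $d\ge3$ with $n>2d$. We prove that the space of holomorphic maps $\mathbb P^1\to X$ of degree $e$ has the homotopy type of the space of continuous maps, in a range growing linearly with $e$. This holds for based and for unbased maps. We also prove that the space of holomorphic maps is irreducible of the expected dimension for every $e$.

## 1. Introduction

Segal [Se] proved that the space of based rational curves of degree $e$ in projective space approximates the double loop space as $e\to\infty$. The Cohen–Jones–Segal conjecture predicts the same behaviour for Fano varieties; see [CJS] and the discussion in [DLTT]. It is the topological counterpart of Manin's conjecture.

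**Previous results on the topology.** Segal's theorem has been extended to:

- Grassmannians [Ki], flag varieties [BHMM], toric varieties [Gu], and certain varieties with a dense orbit of a solvable group [BHM];
- certain blowups of projective space, including the quintic del Pezzo surface [DT], and quartic del Pezzo surfaces [DLTT], in homology.

To my knowledge, no case was known for a hypersurface of degree at least $3$ and dimension at least $3$. The closest results use the circle method and need more than $2^d(d-1)$ variables. For affine hypersurfaces, Browning and Sawin [BS1] constructed a spectral sequence for the compactly supported cohomology in a range, and conjectured a comparison with the double loop space. For projective hypersurfaces, Bilu–Browning [BB] and Burel [Bu] proved stabilization in a completed Grothendieck ring, which does not determine Betti numbers.

**Previous results on the dimension.** The space of rational curves has the expected dimension on a *general* hypersurface when $n\ge d+3$ [RY], and on smooth cubics of dimension at least $4$ [CS]. For *every* smooth hypersurface this is known when $n>(2d-1)2^{d-1}$ [BV, BS2]. Hase-Liu [Ha] recently made the number of variables in the function field circle method quadratic in $d$. For lines, see Beheshti–Riedl [BR] and Yu's proof [Yu] of the de Jong–Debarre conjecture.

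**New results.** Throughout, $X=\{F=0\}\subset\mathbb P^{n-1}$ is a smooth complex hypersurface of degree $d$, with
$$d\ge3,\qquad n\ge 2d+1 .$$
Write $\mathrm{Hol}_e(X)$ for the space of holomorphic maps $\mathbb P^1\to X$ of degree $e$. Fix any point $o\in X$, and let $\mathrm{Hol}^*_e(X)$ be the subspace of maps with $f(\infty)=o$. A map is *$r$-connected* if it is bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$.

**Theorem A.** *Let $r\ge1$ and $e\ge 20n^2(r+n)$. Then the inclusions*
$$\mathrm{Hol}^*_e(X)\to\Omega^2_eX,\qquad \mathrm{Hol}_e(X)\to\mathrm{Map}_e(S^2,X)$$
*are $r$-connected.*

In particular $\pi_i\mathrm{Hol}^*_e(X)\cong\pi_{i+2}X$ for $1\le i<r$, and the spaces $\mathrm{Hol}_e^*(X)$ satisfy integral homological stability. No exceptional curves have to be removed. The theorem covers, for example, all smooth cubics of dimension at least $5$.

**Theorem B.**

1. *Let $W$ be a smooth projective variety with $\dim W<\dim X$, and let $W\to X$ be generically finite onto its image. If $H$ is the pullback of the hyperplane class, then $K_W+(n-d-1)H$ is pseudoeffective.*
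2. *For every $e\ge1$, the space $\mathrm{Hol}_e(X)$ is irreducible of dimension $(n-d)e+n-2$. The non-free maps have codimension at least $e+1$.*

The bound on $n$ is sharp in (1), because the Fermat hypersurface with $n=2d$ contains a $\mathbb P^{d-1}$. For $n=2d-2$, maps into linear subspaces of the Fermat hypersurface violate (2) when $e$ is large.

**Method.** We use the main idea of Farb, Wolfson and Wood [FWW]. They view coprime tuples as an open subset of the space of all tuples, and push the constant sheaf forward along this inclusion. The result is locally a tensor product of contributions from single points, as the Euler product for the density of coprime tuples predicts.

We apply this idea to coprime solutions of $F=0$, inside the singular cone $Q$ of all polynomial solutions. The local factors are now too complicated to compute, but we only need their independence. On a cone, the cohomology of an equivariant complex is its stalk at the vertex, and stalks commute with tensor products. Together with the dimension estimates of §§2–3, this shows that conditions at finitely many points are cohomologically independent (§4). A sieve then passes from finite sets to the whole sphere (§5).

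Several other ideas are borrowed.

- The Chern class inequality in §2 is a variant of one in [Yu], which develops an approach of Landsberg and Tommasi.
- Controlling non-free curves by adjoint divisors follows [LT, LRT].
- The local model in §4 adapts Drinfeld's model of arc spaces [Dr], and restriction to the diagonal is used as in [FL].
- The sieve is modelled on manifold calculus [GW].

**Notation.** Put $\iota=n-d$ and $b=\iota-1$, so that $b\ge d\ge3$. Let $Y\subset\mathbb C^n$ be the cone over $X$, and let $Y^\circ=Y\setminus0$. The space $Y^\circ$ is $(n-3)$-connected [Mi, Theorem 5.2].

## 2. Proof of Theorem B(1)

We use three published results.

- **(M1)** [BCHM, Corollary 1.3.3] If $(W,\Delta)$ is a projective $\mathbb Q$-factorial klt pair and $K_W+\Delta$ is not pseudoeffective, then some $(K_W+\Delta)$-minimal model program ends with a Mori fibre space.
- **(M2)** [Ko, Theorem 18.22] Suppose $(U,\sum b_iB_i)$ is log canonical at a point lying on all the effective Weil divisors $B_i$. If $K_U$ and all $B_i$ are $\mathbb Q$-Cartier, then $\sum b_i\le\dim U$.
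- **(M3)** [Fu, Example 12.1.7] For a globally generated bundle $E$, the classes $c_i(E)$ and $c_1(E)c_i(E)-c_{i+1}(E)$ have nonnegative degree on effective cycles of the appropriate dimension.

Suppose that $K_W+bH$ is not pseudoeffective.

**Step 1: a Mori fibre space.** Take $M>b$ general hyperplane pullbacks $H_i$, and put $\Delta=\frac bM\sum H_i$. The pair $(W,\Delta)$ is klt. By (M1) there is a birational contraction to a $\mathbb Q$-factorial klt pair $(W',\Delta')$, with a fibration on whose fibres $-(K_{W'}+\Delta')$ is ample.

Push the system of hyperplane pullbacks forward to $W'$, and let $H'$ be its class. Off its base locus, this system defines a morphism to $X$ under which $\mathcal O(1)$ pulls back to $\mathcal O(H')$.

Let $\Gamma$ be a component of the base locus. It lies on the pushforward of every $H_i$. The pair $(W',(1+\varepsilon)\Delta')$ is klt for small $\varepsilon>0$. Cutting by $\dim\Gamma$ general very ample divisors and applying (M2) gives $\operatorname{codim}\Gamma>b\ge d$.

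Let $Z$ be a general fibre, and write $H'$ also for its restriction to $Z$. Then:

- $Z$ is normal, of dimension $m$ with $1\le m\le n-3$;
- $L=-(K_Z+bH')$ is ample;
- there is an open set $U\subset Z$, with complement of codimension greater than $d$, and a morphism $\psi:U\to X$ which is generically an immersion and has $\psi^*\mathcal O(1)=\mathcal O(H')$.

**Step 2: the Gauss map.** On the smooth locus of $U$, the Plücker coordinates of the Gauss map of $\psi$ are the components of $\psi\wedge\partial_1\psi\wedge\dots\wedge\partial_m\psi$. They are sections, not all zero, of
$$K_Z+(m+1)H'\sim_{\mathbb Q}(m+1-b)H'-L. \tag{2.1}$$
They extend to $Z$ by normality. Since $H'$ is effective and $L$ is ample, $m+1-b>0$. Putting $c=n-1-m$, we obtain
$$2\le c\le d\le m,\qquad m+1-b=d+1-c.$$

A general complete intersection $Z_0\subset Z$ of dimension $c$ lies in $U$. Let $\nu:\widetilde Z_0\to Z_0$ be a resolution on which the Gauss map is a morphism. The pullback $h$ of the hyperplane class is base point free and big. Let $E$ be the pullback of the universal quotient bundle of $\mathbb C^n$. It is globally generated of rank $c$.

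Raise the Plücker coordinates to a power that makes (2.1) Cartier, and pull them back. This shows that $\nu^*(K_Z+(m+1)H')-c_1(E)$ is $\mathbb Q$-effective. Hence
$$(d-1)h-c_1(E)\equiv\nu^*L+(c-2)h+(\text{effective}). \tag{2.2}$$

**Step 3: Chern classes.** Put $u_i=c_i(E)h^{c-i}/(d-1)^i$. By (M3) and (2.2), for $0\le i<c$,
$$(d-1)^{i+1}(u_i-u_{i+1})\ \ge\ \big((d-1)h-c_1(E)\big)c_i(E)h^{c-i-1}\ \ge\ \nu^*L\cdot c_i(E)h^{c-i-1}\ \ge\ 0 .$$
The last inequality is strict for $i=0$. Thus $u_0>u_1\ge\dots\ge u_c\ge0$, and so $\sum(-1)^iu_i>0$.

On the other hand, $\nabla F(\psi)$ annihilates the affine tangent spaces of the image of $\psi$. It vanishes nowhere, because $X$ is smooth. So it defines a nowhere vanishing section of $E^\vee\otimes\mathcal O((d-1)h)$. The top Chern class of this bundle is $(d-1)^c\sum(-1)^iu_i$, which must therefore be zero. This is a contradiction. ∎

## 3. Dimension estimates

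**Proposition 3.1.** *Let $e,N\ge0$. The set of $f\in\mathrm{Hol}_e(X)$ for which $f^*T_X(-N)$ is not globally generated has dimension at most $be+(n-2)N+n-3$.*

*Proof.* Let $\Sigma$ be a component of this set. Fix $N$ distinct points of $\mathbb P^1$, and let $\Sigma'$ be a reduced component of a nonempty fibre of the evaluation map $\Sigma\to X^N$. It suffices to prove that $\dim\Sigma'\le be+n-3$.

Tangent vectors to $\Sigma'$ lie in $H^0(f^*T_X(-N))$. This bundle has a negative summand, so these vectors span no fibre of $f^*T_X$. Hence $\mathbb P^1\times\Sigma'\to\mathbb P^1\times X$ is not dominant.

Let $\pi:\mathcal W\to\mathbb P^1$ be a resolution of the closure of the image. The maps in a dense open subset of $\Sigma'$ lift to a family of sections of $\pi$ that dominates $\mathcal W$. Since $\pi$ has a section, its general fibre $W$ is connected. Also $\dim W\le n-3$, and Theorem B(1) applies to $W$.

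For rational $\varepsilon>0$, choose $\Delta\sim_{\mathbb Q}(b+\varepsilon)H$ with $(\mathcal W,\Delta)$ klt. Then $(K_{\mathcal W}+\Delta)|_W$ is big. So for sufficiently divisible $l$, the bundle $\pi_*\mathcal O(l(K_{\mathcal W/\mathbb P^1}+\Delta))$ is nonzero. Direct images of relative log pluricanonical bundles of log canonical pairs are weakly positive [Fj, Theorem 1.1]. On $\mathbb P^1$ this means globally generated, so our bundle has a nonzero section. Letting $\varepsilon\to0$, we find that $K_{\mathcal W/\mathbb P^1}+bH$ is pseudoeffective.

A general section $C$ in our dominant family has nonnegative degree on this class, and has globally generated normal bundle $N_C$. Therefore
$$\dim\Sigma'\le h^0(N_C)=-K_{\mathcal W/\mathbb P^1}\cdot C+\dim W\le be+n-3.\qquad∎$$

Recall that $f$ is *free* if $f^*T_X$ is globally generated. The free maps form a smooth open set of dimension $\iota e+n-2$. The case $N=0$ therefore gives $\dim\mathrm{Hol}_e(X)\le\iota e+n-2$ for all $e\ge0$.

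Now fix $e\ge1$ and put
$$\mathcal V=\mathcal O_{\mathbb P^1}(e)^n,\qquad V=H^0(\mathcal V),\qquad Q=\{x\in V:F(x)=0\},\qquad Q^\times=Q\setminus0 .$$
The cone $Q$ is defined by $de+1$ equations. Its expected dimension is
$$v=\iota e+n-1.$$
Each $x\in Q^\times$ has a divisor of common zeros $G(x)$, and defines a map $f_x:\mathbb P^1\to X$ of degree $e-\deg G(x)$. These data determine $x$ up to a scalar. Hence
$$\dim\{x\in Q^\times:\deg G(x)\ge j\}\le v-bj\le v-3j. \tag{3.1}$$

*Proof of Theorem B(2).* By (3.1), $Q$ is a complete intersection of pure dimension $v$, and the locus $G(x)=0$ is dense in it. This locus is a $\mathbb C^*$-bundle over $\mathrm{Hol}_e(X)$. The codimension bound now follows from Proposition 3.1.

The scheme $Q$ is smooth wherever $G(x)=0$ and $f_x$ is free. So it is smooth in codimension one, and hence normal by Serre's criterion. Being a cone, it is connected, and therefore irreducible. ∎

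## 4. Independence at finitely many points

Fix a coefficient field $\Bbbk$. Since $Y^\circ$ is invariant under scaling, it defines a subset of each fibre of $\mathcal V$. Put $A_t=Y^\circ$ for $t\ne\infty$. Let $A_\infty$ be either $Y^\circ$ (the *unbased case*) or the punctured line over $o$ (the *based case*). For a nonempty finite set $I\subset\mathbb P^1$, put
$$Q_I=\{x\in Q: x(t)\in A_t\text{ for all }t\in I\}.$$

**Theorem 4.1.** *Let $S\subset\mathbb P^1$ satisfy $1\le|S|\le k$, and let $e\ge n^2k$. Then evaluation $Q_S\to\prod_{t\in S}A_t$ induces an isomorphism on $H^i(-;\Bbbk)$ for $i\le k-n-2$.*

The case of one point is elementary. Choose an affine coordinate $z$ vanishing at $t$. The homotopy $x(z)\mapsto x(\tau z)$, $0\le\tau\le1$, shows that
$$Q_{\{t\}}\to A_t\ \text{ is a homotopy equivalence.} \tag{4.1}$$

For the rest of this section fix $S,k,e$ as in the theorem. We regard $S$ as a reduced divisor, of degree $s$.

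### 4.1. Depth

Say that a constructible complex has *depth $\ge a$* if it lies in ${}^pD^{\ge a}$ for the middle perversity. This condition is local in the analytic topology. We use the following standard facts [BBD, §§2, 4; KS, §§3.7, 10.3].

- **(P1)** The constant sheaf on a complex manifold of dimension $a$ has depth $\ge a$. Depth bounds add under external tensor product.
- **(P2)** Restriction to the zero set of one function lowers depth by at most one.
- **(P3)** For a locally closed embedding $j$, the functor $Rj_*$ does not lower depth.
- **(P4)** If $\mathcal F$ has depth $\ge a$ and $Z$ is a closed algebraic subset, then $i_Z^!\mathcal F$ lies in degrees $\ge a-\dim Z$. So removing $Z$ does not change hypercohomology in degrees $\le a-\dim Z-2$.
- **(P5)** The hypercohomology of a scaling-equivariant complex on a vector space is its stalk at $0$.

We will construct complexes of large depth on $Q^\times$ that factor exactly over the points of $S$. Outside a small set, they will agree with the pushforwards of the constant sheaves on the $Q_I$.

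### 4.2. An auxiliary direction

Fix an integer $a\ge v$ and put $\mu=a+(d-1)e$. For $\xi\in H^0(\mathcal O(a))^n$, write $\partial_\xi F=\sum\xi_i\partial_iF$. Thus $\partial_\xi F(x)\in H^0(\mathcal O(\mu))$ for $x\in V$. Put $T(x)=S\cup\operatorname{supp}G(x)$.

**Lemma 4.2.** *There are a nowhere vanishing $\xi$ and a closed algebraic set $B\subset Q^\times$ of dimension at most $v-k$ with the following properties.*

1. *For every $x\in Q^\times$, the section $\partial_\xi F(x)$ is nonzero. Denote its divisor by $D(x)$.*
2. *For $x\notin B$, the part $D_T$ of $D(x)$ supported on $T(x)$ satisfies $\deg(2D_T+S)\le nk$, and $f_x^*T_X(-nk)$ is globally generated.*

*Proof.* Write $x=gx'$, where $g$ has divisor $G(x)$. Then $\partial_\xi F(x)=g^{d-1}\partial_\xi F(x')$, and $\nabla F(x')$ vanishes nowhere. So vanishing of $\partial_\xi F(x')$ on a given divisor of degree $l\le a+1$ imposes $l$ independent linear conditions on $\xi$.

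Count dimensions of pairs $(x,\xi)$, and take $\xi$ general, so in particular nowhere vanishing. The case $l=a+1>v$ gives (1). The case $l=k$ shows that, outside a constructible set of dimension at most $v-k$, the section $\partial_\xi F(x')$ has fewer than $k$ zeros on $T(x)$, counted with multiplicity.

By (3.1) we may also discard those $x$ with $\deg G(x)\ge k$. For the remaining $x$ we have $\deg D_T\le dk$, so $\deg(2D_T+S)\le(2d+1)k\le nk$.

Finally, by Proposition 3.1, the $x$ for which $f_x^*T_X(-nk)$ is not globally generated form a set of dimension at most
$$\max_j\big[j+1+b(e-j)+(n-2)nk+n-3\big]=v-e-1+n(n-2)k\le v-k .$$
Let $B$ be the closure of the union of these three sets. ∎

### 4.3. The local model

Let $\Lambda\cong\mathcal O(e-a)$ be the line subbundle of $\mathcal V$ spanned by $\xi$. For an effective divisor $D$, put
$$\mathcal V_D=\Lambda(-D-S)+\mathcal V(-2D-S)\subset\mathcal V.$$
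Let $q$ and $\sigma$ be local equations of $D$ and $S$. In a local frame starting with $\xi$, we have $\mathcal V_D=q\sigma\mathcal O\oplus(q^2\sigma\mathcal O)^{n-1}$.

Let $\mathcal M$ be the set of pairs $(D,y)$, with $D\in\operatorname{Sym}^\mu\mathbb P^1$ and $y\in H^0(\mathcal V/\mathcal V_D)$, such that
$$\partial_\xi F(y)\equiv0\pmod D,\qquad F(y)\equiv0\pmod{2D+S}. \tag{4.2}$$
The first condition is clearly independent of the local lift of $y$. Given the first, so is the second, because
$$F(y+q\sigma\lambda\xi)\equiv F(y)+q\sigma\lambda\,\partial_\xi F(y)\pmod{q^2\sigma^2}. \tag{4.3}$$

The set $\mathcal M$ is a closed algebraic subset of a vector bundle of rank $(\mu+s)+(n-1)(2\mu+s)$ over $\operatorname{Sym}^\mu\mathbb P^1$. Locally it is defined by $\mu+(2\mu+s)$ equations.

For nonempty $I\subset S$, let $j_I:\mathcal M_I\hookrightarrow\mathcal M$ be the locus where $y(t)\in A_t$ for all $t\in I$. Put $\mathcal F_I=Rj_{I*}\Bbbk$. The locus $\mathcal M_I$ is open in a subset defined by fewer than $n$ further equations. So (P1)–(P3) give
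$$\operatorname{depth}\mathcal F_I\ge(n-1)(2\mu+s)-\mu-n. \tag{4.4}$$

Given $(D,y)\in\mathcal M$, choose disjoint small discs around the points of $\operatorname{supp}(D+S)$. For nearby pairs, both the data and the conditions (4.2) split over these discs. So $\mathcal M$ is locally a product with one factor for each disc, and $y(t)$ depends only on the factor at $t$. By the Künneth formula, cup product gives
$$\mathcal F_I\otimes\mathcal F_J\xrightarrow{\ \sim\ }\mathcal F_{I\cup J}\qquad\text{if }I\cap J=\emptyset. \tag{4.5}$$

Define a scaling-equivariant morphism
$$\rho:Q^\times\to\mathcal M,\qquad x\mapsto\big(D(x),\ x\bmod\mathcal V_{D(x)}\big),$$
and put $\mathcal G_I=\rho^*\mathcal F_I$.

**Lemma 4.3.** *The complex $\mathcal G_I$ has depth $\ge v-n$ on all of $Q^\times$.*

*Proof.* Let $P\subset\mathcal M\times H^0(\mathcal V/\Lambda)$ consist of the triples $(D,y,\bar x)$ for which $y$ and $\bar x$ have the same image in $(\mathcal V/\Lambda)|_{2D+S}$. It is locally defined by $(n-1)(2\mu+s)$ equations. Since $\mathcal V/\Lambda$ is globally generated, $h^0(\mathcal V/\Lambda)=(n-1)e+a+n-1$. By (4.4), (P1) and (P2), the pullback of $\mathcal F_I$ to $P$ has depth at least
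$$(n-1)e+a+n-1-\mu-n=v-n .$$
It therefore suffices to show that $x\mapsto(\rho(x),x\bmod\Lambda)$ is a local isomorphism $Q^\times\to P$ of reduced analytic spaces.

Let $x_0\in Q^\times$ have image $p_0$, and let $p=(D,y,\bar x)$ vary near $p_0$. Work on a small disc with coordinate $z$, and take $q=q_p$ and $\sigma$ to be monic polynomials. Choose a section $\tilde x_p$ of $\mathcal V$ on the disc, holomorphic in $(z,p)$, with
$$\tilde x_p\equiv y\bmod\mathcal V_D,\qquad\tilde x_p\equiv\bar x\bmod\Lambda,\qquad\tilde x_{p_0}=x_0 .$$
To do so, use a frame starting with $\xi$. The last $n-1$ coordinates are those of $\bar x$. The first is the polynomial remainder representing $y_1$ modulo $q\sigma$, plus $q\sigma$ times a suitable fixed function of $z$.

By (4.2), (4.3) and Weierstrass division,
$$\Theta(z,p,\lambda)=F(\tilde x_p+q\sigma\lambda\xi)/(q^2\sigma)$$
is holomorphic. It vanishes at $(z,p_0,0)$. Its $\lambda$-derivative there is $\partial_\xi F(x_0)/q_{p_0}$, which vanishes nowhere. By the implicit function theorem, $\Theta=0$ has a unique small solution $\lambda(z,p)$.

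Cover $\mathbb P^1$ by finitely many such discs and shrink them slightly. By uniqueness, the sections $\tilde x_p+q\sigma\lambda\xi$ agree on overlaps for $p$ near $p_0$. They define $x_p\in Q^\times$, depending holomorphically on $p$. We have $D(x_p)\ge D$, with equality because the degrees agree. So $x_p$ maps to $p$. Uniqueness also shows that any $x$ near $x_0$ with image $p$ equals $x_p$. ∎

Since $\rho^{-1}(\mathcal M_I)=Q_I$, there is a base change map
$$\beta_I:\mathcal G_I\to Rj'_{I*}\Bbbk,\qquad\text{where } j_I':Q_I\hookrightarrow Q^\times .$$

**Lemma 4.4.** *The map $\beta_I$ is an isomorphism on $Q^\times\setminus B$.*

*Proof.* Let $x_0\notin B$. Write $T=T(x_0)$, $G=G(x_0)$, $f=f_{x_0}$ and $E=2D_T+S$. Then $\deg E\le nk\le e$.

Choose disjoint small discs around the points of $T$, whose closures contain no other point of $D(x_0)$. Let $\mathcal M_T$ be the space of pairs $(D,y)$ satisfying (4.2), where $D$ lies in these discs and has the same degree as $D_T$ in each. Near $\rho(x_0)$, the space $\mathcal M_T$ is a factor of $\mathcal M$, and $\mathcal F_I$ is pulled back from this factor. So it suffices to prove base change for the induced map $\rho_T$ from a neighbourhood of $x_0$ to $\mathcal M_T$.

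Take a finite-dimensional space of bounded holomorphic functions on the union of the discs, containing $1$ and surjecting onto $H^0(\mathcal O_E)$. Let $\mathcal U$ be a small neighbourhood of $1$ in it. Each $u\in\mathcal U$ acts on $\mathcal M_T$ by $(D,y)\mapsto(D,uy)$, preserving the conditions $y(t)\in A_t$.

We claim that the map $\Psi(x,u)=u\cdot\rho_T(x)$ is smooth at $(x_0,1)$, that is, locally a product projection with manifold fibre. This implies the lemma. Indeed, base change then holds for $\Psi$. The automorphism $(m,u)\mapsto(um,u)$ of $\mathcal M_T\times\mathcal U$ identifies the base change map for $\Psi$ with the pullback of the one for $\rho_T$.

To prove the claim, consider the triples $((D,y),u,x)\in\mathcal M_T\times\mathcal U\times V$ with $ux\equiv y\bmod\mathcal V_D$. Since $\deg(2D+S)\le e$, they form an affine bundle over $\mathcal M_T\times\mathcal U$. On this space, $F(x)$ is a section of the vector bundle with fibres $H^0(\mathcal O(de)(-2D-S))$. Near our point, its zero set is the graph of $\Psi$. So it suffices to show that the derivative of this section along the fibre over $\rho_T(x_0)$ is surjective.

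Tangent vectors to that fibre are the pairs $(\dot u,\dot x)$ with $\dot x+\dot ux_0\in\mathcal V_{D_T}$ near $T$. Thus $\dot x$ ranges over $H^0(\mathcal V')$, where $\mathcal V'=\mathcal V_{D_T}+\mathcal Ox_0$. The derivative is induced by the sheaf map
$$\nabla F(x_0):\mathcal V'\to\mathcal O(de)(-E).$$
This map is surjective off $T$, where $x_0$ does not vanish. At points of $T$ it is already surjective on $\Lambda(-D_T-S)$. It remains to show that its kernel $\mathcal K'$ has $H^1=0$.

The kernel $\mathcal K$ of $\nabla F(x_0)$ on $\mathcal V$ sits in the Euler sequence
$$0\to\mathcal O(G)\to\mathcal K\to f^*T_X(G)\to0,$$
and $\mathcal K'\supset\mathcal K(-E)+\mathcal Ox_0$. So $\mathcal K'\cap\mathcal O(G)$ is a line bundle with a nonzero section, and has $H^1=0$. The image of $\mathcal K'$ in $f^*T_X(G)$ contains the globally generated bundle $f^*T_X(G-E)$ with torsion quotient, so it also has $H^1=0$. Hence $H^1(\mathcal K')=0$. ∎

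### 4.4. Proof of Theorem 4.1

The source of $\beta_I$ has depth $\ge v-n$ by Lemma 4.3, and so does its target by (P1)–(P3). Since $\dim B\le v-k$, Lemma 4.4 and (P4) give
$$H^i(Q^\times,\mathcal G_I)\cong H^i(Q_I;\Bbbk)\qquad\text{for } i\le k-n-2, \tag{4.6}$$
compatibly with cup products.

Let $\overline{\mathcal G}_I$ be the derived pushforward of $\mathcal G_I$ to $V$. It is scaling-equivariant and has depth $\ge v-n$. Let $I$ and $J$ be disjoint. By (P5),
$$H^*(Q^\times,\mathcal G_I)\otimes H^*(Q^\times,\mathcal G_J)\cong H^*(V,\overline{\mathcal G}_I\otimes\overline{\mathcal G}_J).$$
The complex on the right is the restriction of an external product to the diagonal of $V\times V$. Its depth is therefore at least
$$2(v-n)-n(e+1)=(n-2d)e-n-2\ge k-n,$$
where we again use $n>2d$. By (P4), removing the origin does not change its cohomology in degrees $\le k-n-2$. Off the origin it equals $\mathcal G_{I\cup J}$, by (4.5).

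Induction on $|I|$ and (4.6) now show that the cup product $\bigotimes_{t\in S}H^*(Q_{\{t\}})\to H^*(Q_S)$ is an isomorphism in degrees $\le k-n-2$. The theorem follows from (4.1). ∎

## 5. From finite sets to the sphere

Fix $r\ge1$, put $k=20(r+n)$, and assume $e\ge n^2k$. Let $\mathcal A=Q_{\{\infty\}}$. Let $\mathcal T$ be the space of *continuous* sections $x$ of $\mathcal V$ with $F(x)=0$ and $x(\infty)\in A_\infty$. For $\mathcal X=\mathcal A$ or $\mathcal T$ and a compact set $K\subset\mathbb P^1$, let $\mathcal X_K\subset\mathcal X$ be the open set of sections with no zero on $K$.

**Proposition 5.1.** *The relative homology of the map $\mathcal A_{\mathbb P^1}\to\mathcal T_{\mathbb P^1}$, with coefficients in $\Bbbk$, vanishes in degrees $\le r$.*

Identify $\mathbb P^1$ topologically with the boundary of $[0,1]^3$, with $\infty$ a vertex. A *box* is a point, closed segment or closed rectangle in this boundary, parallel to the axes. A *polyhedron* is a finite union of boxes.

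For a polyhedron $K$ and a list of boxes $R_\bullet=(R_1,\dots,R_j)$, consider the pair
$$\Big(\mathcal X_K,\ \bigcup_{l}\mathcal X_{K\cup R_l}\Big). \tag{5.1}$$
The complement of the second space in the first consists of the sections that vanish somewhere on each $R_l$ and nowhere on $K$.

The inclusion $\mathcal A\to\mathcal T$ induces a map between the relative chain complexes of these pairs. Let $\mathsf C_i(K;R_\bullet)$ be the homology of its mapping cone. Write $\mathsf C_i(K)$ when the list is empty. We must show that $\mathsf C_i(\mathbb P^1)=0$ for $i\le r$.

The sequence of a triple and excision give exact sequences
$$\cdots\to\mathsf C_i(K\cup R;R_\bullet)\to\mathsf C_i(K;R_\bullet)\to\mathsf C_i(K;R,R_\bullet)\to\mathsf C_{i-1}(K\cup R;R_\bullet)\to\cdots. \tag{5.2}$$
Induction on $j$ gives two consequences, in which $I$ ranges over all subsets of $\{1,\dots,j\}$.

- **(S1)** If $\mathsf C_i(K\cup\bigcup_{l\in I}R_l)=0$ for all $I$ and all $i\le m$, then $\mathsf C_i(K;R_\bullet)=0$ for $i\le m$.
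- **(S2)** If $\mathsf C_{i+|I|}(K;(R_l)_{l\in I})=0$ for all $I$, then $\mathsf C_i(K\cup R_1\cup\dots\cup R_j)=0$.

Call $(K;R_\bullet)$ *admissible* if $R_l\cap R_{l'}\subset K$ whenever $l\ne l'$.

**Lemma 5.2.**

1. *If $K$ is finite and $|K|<k$, then $\mathsf C_i(K)=0$ for $i\le k-n-2$.*
2. *If $(K;R_1,\dots,R_j)$ is admissible, then $\mathsf C_i(K;R_\bullet)=0$ for $i<3j-n$.*

*Proof.* Put $K^+=K\cup\{\infty\}$. Let $\Gamma(K)$ be the space of sections of the $Y^\circ$-bundle over $K^+$ whose value at $\infty$ lies in $A_\infty$.

Restriction $\mathcal T_K\to\Gamma(K)$ is a homotopy equivalence. To see this, choose a neighbourhood that deformation retracts to $K^+$, and lift the deformation to $\mathcal O(e)$. Choose a cutoff function $\chi$ supported in this neighbourhood and equal to $1$ on $K^+$. Extending along the retraction and multiplying by $\chi$ gives a right inverse to restriction. It is a homotopy inverse: first deform $x$ linearly to $\chi x$, and then follow the deformation retraction. All these sections take values in $Y$, because $Y$ is a cone.

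Part (1) now follows from Theorem 4.1 with $S=K^+$.

For (2) we may assume $j\ge1$. We show that the homology of (5.1) vanishes below degree $3j-n$ for both choices of $\mathcal X$.

*The case $\mathcal X=\mathcal A$.* By admissibility, a section in the complement has at least $j$ distinct zeros. So the complement is a closed subset of $\mathcal A_K\cap Z$, where $Z=\{x\in\mathcal A:\deg G(x)\ge j\}$. The constant sheaf on $\mathcal A$ has depth $\ge v-n$, and $\dim Z\le v-3j$ by (3.1). By (P4), $i_Z^!\Bbbk$ lies in degrees $\ge3j-n$. Hence cohomology with supports in any closed subset of $\mathcal A_K\cap Z$ vanishes below that degree. The same holds for the dual relative homology.

*The case $\mathcal X=\mathcal T$.* Each map $\Gamma(K\cup R_l)\to\Gamma(K)$ is a fibration. Its fibres are $(n-5)$-connected, because $Y^\circ$ is $(n-3)$-connected and $\dim R_l\le2$. By admissibility, $\Gamma(K\cup\bigcup_{l\in I}R_l)$ is the fibre product of these fibrations for $l\in I$.

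The union in (5.1) is weakly equivalent to the homotopy colimit of the intersections of its open pieces. It is thus equivalent to the fibrewise join of the $j$ fibrations, whose fibres are $(j(n-3)-2)$-connected. So the relative homology vanishes below degree $j(n-3)$, which is at least $3j$. ∎

*Proof of Proposition 5.1.* Put
$$r_2=r,\qquad r_1=3r_2+2n,\qquad r_0=3r_1+2n=9r+8n.$$
We prove by induction on $\delta=0,1,2$ that $\mathsf C_i(K)=0$ for all $i\le r_\delta$ and all polyhedra $K$ of dimension at most $\delta$.

**The case $\delta=0$.** By (S2), it suffices to show that $\mathsf C_{i+j}(\emptyset;t_1,\dots,t_j)=0$ for distinct points $t_l$ and $i\le r_0$. If $j>r_0+n$, this follows from Lemma 5.2(2). Otherwise $j<k$ and $i+j\le2r_0+n\le k-n-2$, so it follows from Lemma 5.2(1) and (S1).

**The cases $\delta=1,2$.** Consider admissible tuples $(K;R_1,\dots,R_j)$ with $\dim K<\delta$ and all $\dim R_l\le\delta$. Give a box weight $1$ if it has dimension $\delta$, and weight $2$ otherwise. Let $w$ be the total weight, so $j\le w\le2j$. We claim that
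$$\mathsf C_i(K;R_\bullet)=0\qquad\text{for }i\le r_\delta+w. \tag{5.3}$$
This suffices. Subdivide a given polyhedron of dimension at most $\delta$ along a grid, and apply (S2) to its $(\delta-1)$-skeleton and its $\delta$-cells.

If $j>r_\delta+n$, then $r_\delta+w<3j-n$, and Lemma 5.2(2) gives (5.3). We may therefore assume $w\le2(r_\delta+n)$ and argue by downward induction on $w$.

If no box has dimension $\delta$, then (5.3) follows from (S1) and the case $\delta-1$, since $r_\delta+w\le r_{\delta-1}$.

Otherwise write the list as $(R,R_*)$ with $\dim R=\delta$, and let $i\le r_\delta+w$. Bisect $R$ into boxes $R'$ and $R''$ meeting in a box $L$ of dimension $\delta-1$. Since $L$ lies in both halves, (5.2) gives an exact sequence
$$\mathsf C_{i+1}(K\cup L;R',R'',R_*)\to\mathsf C_{i+1}(K;R',R'',R_*)\to\mathsf C_{i+1}(K;L,R_*).$$
The two outer tuples are admissible of weight $w+1$, and $\dim(K\cup L)<\delta$. By induction the outer groups vanish, and hence so does the middle one.

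Since $\mathcal X_{K\cup R}=\mathcal X_{K\cup R'}\cap\mathcal X_{K\cup R''}$, the Mayer–Vietoris sequence now shows that
$$\mathsf C_i(K;R,R_*)\to\mathsf C_i(K;R',R_*)\oplus\mathsf C_i(K;R'',R_*)$$
is injective. A nonzero class in the source thus stays nonzero on one of the halves.

Repeat this, always bisecting in the same direction. We obtain nested boxes $R^{(\nu)}$ on all of which the class stays nonzero. Their intersection $R^{(\infty)}$ is a box of dimension $\delta-1$. By compactness, the open sets $\mathcal X_{K\cup R^{(\nu)}}$ increase to $\mathcal X_{K\cup R^{(\infty)}}$. So the class is nonzero in
$$\varinjlim_\nu\mathsf C_i(K;R^{(\nu)},R_*)=\mathsf C_i(K;R^{(\infty)},R_*).$$
But this last tuple is admissible of weight $w+1$, so the group is zero. This contradiction proves (5.3). ∎

## 6. Proof of Theorem A

We use the following case of the Hamm–Lê theorem on homotopical depth [HL; see also Ey]. *Removing a closed subvariety of codimension at least $3$ from a complex local complete intersection changes neither $\pi_0$ nor $\pi_1$.*

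Proposition 5.1 holds for every field, and the spaces in it have finitely generated homology in each degree. So it also holds with integer coefficients.

**The unbased case.** The cone $Q$ is a contractible complete intersection. By (3.1), the complement of $\mathcal A_{\mathbb P^1}$ in $Q$ has codimension at least $3$. So $\mathcal A_{\mathbb P^1}$ is simply connected. The space $\mathcal T_{\mathbb P^1}$ consists of the sections of a $Y^\circ$-bundle over $S^2$. It is $(n-5)$-connected, hence also simply connected. By Whitehead's theorem, $\mathcal A_{\mathbb P^1}\to\mathcal T_{\mathbb P^1}$ is $r$-connected.

Projectivization gives surjective fibrations
$$\mathcal A_{\mathbb P^1}\to\mathrm{Hol}_e(X),\qquad\mathcal T_{\mathbb P^1}\to\mathrm{Map}_e(S^2,X).$$
The map between their fibres is the weak equivalence $\mathbb C^*\to\mathrm{Map}(S^2,\mathbb C^*)$. So the map between their bases is $r$-connected.

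**The based case.** Fix $y_0\in A_\infty$, and put $Q_0=\{x\in Q:x(\infty)=y_0\}$. This space is contractible, by the homotopy used for (4.1). It is defined by $de$ equations in an affine space of dimension $ne$. Its open subset $G(x)=0$ is $\mathrm{Hol}^*_e(X)$.

Free based maps of degree $e'$ form a smooth variety of dimension $\iota e'$. By Proposition 3.1, the non-free ones have dimension at most $be'+n-3$. So the locus $\deg G(x)=j$ in $Q_0$ has dimension at most
$$\max(\iota e-bj,\ \iota e-e+n-3).$$
Since $e\ge n$, the space $Q_0$ is a complete intersection of dimension $\iota e$, and the complement of $\mathrm{Hol}^*_e(X)$ has codimension at least $3$. Thus $\mathrm{Hol}_e^*(X)$ is simply connected.

Let $\Gamma_0=\{x\in\mathcal T_{\mathbb P^1}:x(\infty)=y_0\}$. It is $(n-5)$-connected. The map $\Gamma_0\to\Omega^2_eX$ is a fibration with contractible fibre $\Omega^2\mathbb C^*$, so it is a weak equivalence.

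The map in Proposition 5.1 is the product of $\mathrm{Hol}^*_e(X)\to\Gamma_0$ with the identity of $\mathbb C^*$. Hence the relative homology of $\mathrm{Hol}_e^*(X)\to\Gamma_0$ vanishes in degrees $\le r$. By Whitehead's theorem, this map is $r$-connected. ∎
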